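\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{open}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Cost}{\mathrm{Cost}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\title{Folded Reed--Solomon Codes Yield Linear-Degree Extractors\\ for Low Min-Entropy}
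\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit randomness extractors for $n$-bit sources of low min-entropy whose seed length is $\log n+O(1)$, which is optimal up to the additive constant. Specifically, we show the following. (1) For every constant error and every min-entropy $k\ge C\log n$, there is an explicit strong extractor with seed length $\log n+O(1)$ and output length $\Omega(k/\log n)$. (2) For every input list size $\ell\le 2^{cn/\log n}$, there is an explicit code for $n$-bit messages, of constant rate and alphabet size $\ell^{O(1)}$, that is list-recoverable from any fixed fraction of errors below $1$ with output list size $n^{O(\log \ell)}$.

This seed length, with output length polynomial in $k$, was previously known only for $k=\Omega(n)$, by a theorem of Zuckerman (Theory of Computing, 2007). An open problem in Vadhan's monograph asks for seed length $\log n+O(1)$ and output length $\Omega(k)$, or even $k^{\Omega(1)}$. We resolve the $k^{\Omega(1)}$ version for every $k$ and come within a factor $O(\log n)$ of the $\Omega(k)$ version.

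The code is a folded Reed--Solomon code in which the field elements of each block are encoded side by side with an algebraic-geometry code. The inner codes leave too many candidates for the usual analysis of concatenation. We show that these candidates nevertheless impose few linear conditions on low-degree polynomials, which is all the outer analysis needs.
\end{abstract}

\section{Introduction}

A random variable $X$ on $\bits^n$ is a \emph{$k$-source} if $\Pr[X=x]\le 2^{-k}$ for every $x$. A function $\Ext\colon\bits^n\times\bits^d\to\bits^m$ is a \emph{$(k,\eps)$-extractor} \cite{NZ96} if, for every $k$-source $X$ and an independent uniform seed $U_d$, the output $\Ext(X,U_d)$ is within statistical distance $\eps$ of uniform. It is \emph{strong} if the pair $(U_d,\Ext(X,U_d))$ is within $\eps$ of uniform. It is \emph{explicit} if it can be computed in time $\poly(n)$.

\paragraph{The degree of an extractor.}
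Many applications run through all $2^d$ seeds, so their cost is governed by the \emph{degree} $2^d$. For constant $\eps$ and $k\le n/2$, any nontrivial extractor has $d\ge\log n-O(1)$, and a random function attains $d=\log n+O(1)$ \cite{NZ96,RT00}. Explicit constructions with $d=O(\log n)$ and $m=\Omega(k)$ are known for all $k$ \cite{LRVW03,GUV09}, but the constant in front of $\log n$ becomes the exponent of a polynomial in the degree.

Several works have brought the degree closer to linear. Ta-Shma, Zuckerman and Safra \cite{TZS06} obtained $d=\log n+O(\log\log n)$ for min-entropy somewhat above $\sqrt n$. Shaltiel and Umans \cite{SU05} obtained $d=(1+\alpha)\log n$ for lower min-entropy. Zuckerman \cite{Zuc07} obtained linear degree for $k=\delta n$, with a constant that depends on $\delta$. This left the following question.

\begin{open}[Vadhan {\cite[Chapter 6]{Vad12}}]\label{open}
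Construct an explicit $(k,0.01)$-extractor with seed length $\log n+O(1)$ and output length $\Omega(k)$, or even $k^{\Omega(1)}$.
\end{open}

To our knowledge, the second version was open even for $k=n^{0.99}$.

\paragraph{List-recovery.}
An encoding map $\Enc\colon\bits^n\to\Sigma^D$ is \emph{$(\rho,\ell,L)$ list-recoverable} if, for all sets $T_1,\dots,T_D\subseteq\Sigma$ of size at most $\ell$, at most $L$ messages $x$ satisfy $\Enc(x)_y\in T_y$ for at least $(1-\rho)D$ indices $y$. Its rate is $n/(D\log|\Sigma|)$. In this paper $n$ is always the message length.

List-recoverable codes are closely related to condensers and extractors \cite{TZ04,GUV09}. If $X$ has min-entropy somewhat above $\log L$, then a random symbol of $\Enc(X)$ has about $\log\ell$ bits of min-entropy, up to a small error. When $|\Sigma|=\ell^{O(1)}$, Zuckerman's extractor applies to this symbol and uses $O(\log|\Sigma|)$ seeds. The total degree is $O(D\log|\Sigma|)$, which is $O(n)$ if the rate is constant. Open Problem~\ref{open} therefore calls for codes of \emph{constant rate} and \emph{alphabet size polynomial in $\ell$}, where $\ell$ is exponential in the number of output bits.

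\paragraph{List-recoverability of folded Reed--Solomon codes.}
Chen and Zhang \cite{CZ25} determined the optimal list size for list-decoding folded Reed--Solomon (RS) codes. They asked for a better understanding of list-recovery, and for better condensers as a consequence. Small output lists for folded RS codes and their subcodes are now known \cite{KRSW23,BCDZ26,BCC26}. The sharpest of these bounds use a folding parameter at least linear in $\ell$, so the alphabet is exponential in $\ell$.

For large $\ell$ there are two earlier options. Parvaresh--Vardy and multiplicity codes give excellent condensers, but at vanishing rate \cite{PV05,GUV09,KT22}. The original analysis of Guruswami and Rudra \cite{GR08} gives constant rate with folding parameter $O(\log\ell)$, but over an alphabet of size $n^{O(\log\ell)}$. A symbol is then only guaranteed to have entropy rate $\Omega(1/\log n)$. Raising this to a constant with the condensers of \cite{Zuc07} multiplies the degree by $\poly(\log n)$.

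\subsection{Main results}

\paragraph{Linear-degree extractors.}
Our main theorem gives the optimal seed length down to logarithmic min-entropy.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is a constant $C$ such that, for all $n\ge2$ and $C\log n\le k\le n$, there is an explicit strong $(k,\eps)$-extractor $\Ext\colon\bits^n\times\bits^d\to\bits^m$ with
\[
d\le\log n+C\qquad\text{and}\qquad m\ge\frac{k}{C\log n}.
\]
\end{theorem}

Thus $m=k^{\Omega(1)}$ for $k\ge(\log n)^{1+\Omega(1)}$, and $m=k^{1-o(1)}$ for $k\ge(\log n)^{\omega(1)}$. Open Problem~\ref{open} does not ask for a strong extractor, so the seed may be included in the output. This covers the remaining values of $k$.

\begin{corollary}\label{cor:open}
For every constant $\eps\in(0,1)$ and all $1\le k\le n$, there is an explicit $(k,\eps)$-extractor with seed length $\log n+O(1)$ and output length $\Omega(\sqrt k)$.
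\end{corollary}

This resolves the second version of Open Problem~\ref{open}. We do not resolve the first version: our output length falls short of $\Omega(k)$ by a factor $O(\log n)$. That factor can be traded against the seed length.

\begin{theorem}\label{thm:tradeoff}
For every $\eps\in(0,1)$ there is a constant $C$ such that, for all $n\ge2$, all $C\log n\le k\le n$ and all integers $1\le\tau\le\log n$, there is an explicit strong $(k,\eps)$-extractor with
\[
d\le\log n+6\tau+C\qquad\text{and}\qquad m\ge\frac{\tau k}{C\log n}.
\]
\end{theorem}

In particular, seed length $(1+\alpha)\log n+O(1)$ suffices to extract $\Omega(\alpha k)$ bits, for any constant $\alpha\in(0,1)$.

\paragraph{List-recovery with large input lists.}
The extractors come from the following family of codes.

\begin{theorem}\label{thm:code}
Let $t\ge10$, $s\ge70$ and $n\ge2$ be integers with $s(\log n+15t)\le n$. There is an $\F_2$-linear map $\Enc\colon\bits^n\to(\bits^M)^D$, computable in time $\poly(n,2^t)$, such that
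\begin{itemize}
\item[(a)] $8st\le M\le10st$, $D$ is a power of two, and $DM\le2^{6t+12}\,n$;
\item[(b)] $\Enc$ is $\bigl(1-2^{-t},\;2^{st/2},\;2^{s(\log n+15t)}\bigr)$ list-recoverable.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:code}
For every constant $\rho<1$ there is $c>0$ such that, for all $n\ge2$ and $2\le\ell\le2^{cn/\log n}$, there is an explicit $\bigl(\rho,\ell,n^{O(\log\ell)}\bigr)$ list-recoverable code for $n$-bit messages with rate $\Omega(1)$ and alphabet size $\ell^{O(1)}$.
\end{corollary}

\paragraph{Averaging samplers.}
An averaging sampler uses a random string to choose points of $\bits^m$. It has accuracy $\eps$ and failure probability $\delta$ if, for every $F\colon\bits^m\to[0,1]$, the average of $F$ over the chosen points is within $\eps$ of the mean of $F$ with probability at least $1-\delta$.

\begin{corollary}\label{cor:sampler}
For every constant $\eps\in(0,1)$ and all integers $m,u\ge1$, there is an explicit averaging sampler over $\bits^m$ with accuracy $\eps$ and failure probability $2^{-u}$ that uses $u+O(m\log(u+m))$ random bits and $O(u+m\log(u+m))$ samples.
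\end{corollary}

When $m\log u=o(u)$, this gives $(1+o(1))u$ random bits and $O(u)$ samples at the same time. The sampler obtained from \cite{Zuc07} uses $(1+\alpha)(u+m)$ random bits, and the constant in its number of samples depends on $\alpha$.

\paragraph{Techniques and earlier ideas.}
A block of a folded RS code is a vector over a field $\F_q$ with $q>n$. We encode each entry of the block with the same algebraic-geometry code over a smaller field $\F_r$, whose size is constant when $t$ is. A symbol of the new code collects one inner position from every entry of the block. This keeps the rate constant and removes the factor $\log n$ from the symbol length.

The usual analysis of a concatenated code bounds the number of candidates for each outer block. Here that number can be far too large (Remark~\ref{rem:many}). We bound instead the number of \emph{linear conditions} that the candidates impose on low-degree polynomials. This number is small over the function field of the inner code, and it stays small after reduction modulo a place whose residue field is $\F_q$. This step, Theorem~\ref{thm:cost}, is the new ingredient.

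The other ingredients are known. The outer interpolation and root counting follow Guruswami and Rudra \cite{GR08}, who build on Parvaresh and Vardy \cite{PV05}. Deducing that a polynomial vanishes to high order along a whole curve is the method of Dvir, Kopparty, Saraf and Sudan \cite{DKSS13}, which extends the curve merger of Dvir and Wigderson \cite{DW11}. The inner code is the one in the multiplication algorithm of Chudnovsky and Chudnovsky \cite{CC88}. Function fields were used to shrink the alphabet of Parvaresh--Vardy codes by Guruswami and Patthak \cite{GP08}. Recently, Cohen, Doron and Goldgraber \cite{CDG26} used them for rank condensers, which apply to affine sources.

\paragraph{Notation.}
Logarithms are to base $2$, and $[N]=\{1,\dots,N\}$. For a polynomial $A$ in $Y=(Y_1,\dots,Y_s)$ and $a\in\mathbb N^s$, the Hasse derivative $A^{(a)}$ is defined by $A(Y+W)=\sum_aA^{(a)}(Y)W^a$. We write $|a|=\sum_ia_i$. The polynomial $A$ \emph{vanishes to order $s$} at $z$ if $A^{(a)}(z)=0$ whenever $|a|<s$. For function fields we follow \cite{Sti09}. We write $v_P$ for the valuation at a place $P$, and $\cL(bP)$ for the space of functions whose only possible pole is at $P$, of order at most $b$.

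\paragraph{Paper organization.}
Section~\ref{sec:code} proves Theorem~\ref{thm:code} and Corollary~\ref{cor:code}. Section~\ref{sec:ext} derives the extractors and samplers. Section~\ref{sec:future} lists open questions.

\section{Constant-Rate List-Recoverable Codes over Small Alphabets}\label{sec:code}

Throughout this section, fix $t,s,n$ as in Theorem~\ref{thm:code} and put
\[
h=2^t,\qquad\ell=h^{s/2},\qquad\lambda=16h^2,\qquad r=\lambda^2.
\]
Let $e$ be the least integer with $e\ge3$ and $r^e>\lambda n$, and let $q=r^e$. If $e=3$, then $\log q=12t+24$. Otherwise $q\le r\lambda n$, so $\log q\le\log n+6t+12$. In both cases
\begin{equation}\label{eq:q}
\lambda n<q\le2^{15t}\,n.
\end{equation}

\subsection{The construction}

\subsubsection{The inner code}

We use the tower of Garcia and Stichtenoth \cite{GS96}. Its $i$-th field is $\F_r(x_1,\dots,x_i)$, where $x_{j+1}^\lambda+x_{j+1}=x_j^\lambda/(x_j^{\lambda-1}+1)$.

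\begin{fact}\label{fact:tower}
Let $i\ge1$, let $G=\lambda^i$, and let $K$ be the $i$-th field of this tower.
\begin{itemize}
\item[(a)] $K$ has constant field $\F_r$ and genus $g\le G$. It has a rational place $P_\infty$ and at least $(\lambda-1)G$ other rational places \cite{GS96}.
\item[(b)] If $2g+1\le\lambda^{e-1}(\lambda-1)$, then $K$ has a place of degree $e$ \cite[Corollary 5.2.10]{Sti09}.
\item[(c)] In time $\poly(G,r^e)$ one can list the places of degree $1$ and $e$, compute a basis of $\cL(3GP_\infty)$, and evaluate this basis at the listed places other than $P_\infty$ \cite{SAKSD01,Hes02}.
\end{itemize}
\end{fact}

Part (c) allows time exponential in $e$. The places can therefore be found by decomposing, one at a time, all places of $\F_r(x_1)$ whose degree divides $e$.

Let $G$ be the least power of $\lambda$ with $G\ge e$, so that $G<\lambda e$, and let $K$ be the corresponding field. Put
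\begin{equation}\label{eq:N}
N=\frac{\lambda G}{2}=8h^2G,\qquad\text{so that}\qquad N\le\frac{\lambda^2e}{2}.
\end{equation}
Fix distinct rational places $P_1,\dots,P_N$ other than $P_\infty$. Since $e\ge3$, we have $2g+1\le2\lambda e+1\le\lambda^{e-1}(\lambda-1)$. Hence $K$ has a place $E$ of degree $e$. We identify its residue field with $\F_q$, as an extension of $\F_r$.

Write $\cL=\cL(3GP_\infty)$. The divisor $3GP_\infty-E$ has degree at least $2G>2g-2$. By the Riemann--Roch theorem, the evaluation map $\cL\to\F_q$ at $E$ is surjective. Fix an $\F_r$-linear right inverse $u\mapsto\widetilde u$ of this map, so that $\widetilde u(E)=u$ for all $u\in\F_q$. The inner encoding of $u$ is
\[
\bigl(\widetilde u(P_1),\dots,\widetilde u(P_N)\bigr)\in\F_r^N.
\]
For a vector $z$ over $\F_q$, we define $\widetilde z$ and $\widetilde z(P_j)$ entry by entry.

\subsubsection{The full code}

Let $\kappa=\lceil n/\log q\rceil$. By \eqref{eq:q} and the hypothesis $s(\log n+15t)\le n$, we have $s\le\kappa\le n$ and $\kappa\log q\le2n$. Let $B$ be the least power of two with $Bs\ge4h^2\kappa$. As $s\le\kappa$, we have $B>1$, and so
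\begin{equation}\label{eq:B}
4h^2\kappa\le Bs<8h^2\kappa.
\end{equation}
Let $\gamma$ be a generator of $\F_q^\times$. For $i\in[B]$ and $0\le b<2s$, put $\alpha_{i,b}=\gamma^{2s(i-1)+b}$. These points are distinct, because $2sB<\lambda\kappa<q$.

\begin{definition}[The code]\label{def:code}
Embed $\bits^n$, by an $\F_2$-linear injection, into the polynomials $f\in\F_q[X]$ of degree less than $\kappa$. The $i$-th block of the folded RS encoding of $f$ is
\[
F_i(f)=\bigl(f(\alpha_{i,0}),\dots,f(\alpha_{i,2s-1})\bigr)\in\F_q^{2s}.
\]
The code $\Enc$ has one symbol for each pair $(i,j)\in[B]\times[N]$, namely
\[
\Enc(f)_{i,j}=\widetilde{F_i(f)}(P_j)\in\F_r^{2s}.
\]
\end{definition}

\subsection{The $\Cost$ function and its upper bound}\label{sec:cost}

Let $\cP$ be the space of polynomials in $\F_q[Y_1,\dots,Y_s]$ of total degree at most $hs$. Then
\begin{equation}\label{eq:dim}
\dim\cP=\binom{hs+s}{s}=\prod_{j=1}^s\frac{hs+j}{j}>h^s.
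\end{equation}

\begin{definition}[Cost]
For $Z\subseteq\F_q^s$, let $\cI(Z)\subseteq\cP$ be the $\F_q$-subspace of polynomials that vanish to order $s$ at every point of $Z$. We define $\Cost(Z)=\dim\cP-\dim\cI(Z)$.
\end{definition}

\begin{definition}[Candidates]
Given lists $T_1,\dots,T_N\subseteq\F_r^s$, a vector $z\in\F_q^s$ is a \emph{candidate} if $\widetilde z(P_j)\in T_j$ for at least $N/(2h)$ indices $j\in[N]$.
\end{definition}

\begin{remark}\label{rem:many}
There can be very many candidates. Let $s'=\lfloor\log_r\ell\rfloor=\Omega(s)$, and let every list be $\F_r^{s'}\times\{0\}^{s-s'}$. Then all $q^{s'}$ vectors of $\F_q^{s'}\times\{0\}^{s-s'}$ are candidates. For constant $t$ this is $n^{\Omega(s)}$ vectors, while the interpolation of \cite{GR08} handles only $2^{O(s)}$ per block at constant rate. However, these vectors lie in a subspace of small dimension, so their cost is small. The next theorem shows that the cost is always small.
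\end{remark}

\begin{theorem}\label{thm:cost}
Let $T_1,\dots,T_N\subseteq\F_r^s$ have size at most $\ell$, and let $Z$ be the set of candidates. Then
\[
\Cost(Z)\le\frac{\lambda^2}{2}\cdot\ell\cdot8^s.
\]
\end{theorem}

\begin{proof}
Let $\cA$ be the $\F_r$-space of polynomials in $Y_1,\dots,Y_s$ of total degree at most $hs$ with coefficients in $\cL$. Evaluating the coefficients at $E$ gives a surjective $\F_r$-linear map $\cA\to\cP$, which we write as $A\mapsto\overline A$. We will find a subspace $\cA_0\subseteq\cA$ of small codimension that this map sends into $\cI(Z)$.

\emph{Step 1: the subspace $\cA_0$.} For $A\in\cA$ and $w\in\F_r^s$, each value $A^{(a)}(w)$ lies in $\cL$ and depends $\F_r$-linearly on $A$. Let $\cA_0$ consist of all $A\in\cA$ such that
\begin{equation}\label{eq:mult}
v_{P_j}\bigl(A^{(a)}(w)\bigr)\ge2s-|a|\qquad\text{for all }j\in[N],\ w\in T_j,\ |a|<2s.
\end{equation}
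Functions in $\cL$ are regular at the rational place $P_j$, so one such inequality amounts to at most $2s-|a|$ linear conditions over $\F_r$. The sum of $2s-|a|$ over all $a$ with $|a|<2s$ counts the monomials of degree less than $2s$ in $s+1$ variables. It equals $\binom{3s}{s+1}\le8^s$. Hence $\cA_0$ has codimension at most $N\ell\,8^s$ in $\cA$.

\emph{Step 2: vanishing over $K$.} Let $A\in\cA_0$, let $z\in Z$, and let $c\in\mathbb N^s$ with $|c|<s$. We claim that the function
\[
\psi=A^{(c)}(\widetilde z)\in K
\]
is zero. The coefficients of $A^{(c)}$ and the entries of $\widetilde z$ lie in $\cL$, and $A^{(c)}$ has degree at most $hs$. So $\psi$ has no pole other than $P_\infty$, and its pole order there is at most
\[
3G(hs+1)\le3hG(s+1).
\]

Now let $j$ be an index such that $w=\widetilde z(P_j)$ lies in $T_j$. Expanding around $w$ gives
\[
\psi=\sum_{a\ge c}\binom ac A^{(a)}(w)\,(\widetilde z-w)^{a-c},
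\]
where $\binom ac=\prod_i\binom{a_i}{c_i}$ and $a\ge c$ is meant entry by entry. Every entry of $\widetilde z-w$ vanishes at $P_j$. By \eqref{eq:mult}, the term with index $a$ has valuation at $P_j$ at least
\[
\max(2s-|a|,\,0)+|a|-|c|\;\ge\;2s-|c|\;\ge\;s+1.
\]
Since $z$ is a candidate, this holds for at least $N/(2h)=4hG$ indices $j$. A nonzero $\psi$ would thus have at least $4hG(s+1)$ zeros and at most $3hG(s+1)$ poles, counted with multiplicity. This is impossible, so $\psi=0$.

\emph{Step 3: reduction modulo $E$.} Evaluation at $E$ is a ring homomorphism on the functions regular at $E$, and $\widetilde z(E)=z$. Therefore
\[
\overline A^{\,(c)}(z)=\psi(E)=0.
\]
This holds for every $z\in Z$ and every $|c|<s$, so $\overline A\in\cI(Z)$ for all $A\in\cA_0$. As $\cA\to\cP$ is surjective, $\cI(Z)$ has codimension at most $N\ell\,8^s$ in $\cP$ over $\F_r$. It is an $\F_q$-subspace and $[\F_q:\F_r]=e$, so its codimension over $\F_q$ is at most $N\ell\,8^s/e$. The bound \eqref{eq:N} finishes the proof.
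\end{proof}

\subsection{Putting it together}

For $f\in\F_q[X]$, $i\in[B]$ and $0\le b<s$, define the \emph{window}
\[
W_{i,b}(f)=\bigl(f(\alpha_{i,b}),f(\gamma\alpha_{i,b}),\dots,f(\gamma^{s-1}\alpha_{i,b})\bigr)\in\F_q^s.
\]
It consists of the entries of $F_i(f)$ in positions $b,\dots,b+s-1$. For $\Phi\in\F_q[X,Y_1,\dots,Y_s]$, write
\[
\Phi_f(X)=\Phi\bigl(X,f(X),f(\gamma X),\dots,f(\gamma^{s-1}X)\bigr).
\]
We call $\Phi$ \emph{admissible} if it is nonzero, has degree less than $\kappa$ in $X$, and has total degree at most $hs$ in $Y_1,\dots,Y_s$.

The first lemma is the interpolation step of \cite{GR08}, with cost in place of cardinality.

\begin{lemma}\label{lem:interp}
For $i\in[B]$ and $0\le b<s$, let $Z_{i,b}\subseteq\F_q^s$ satisfy $\Cost(Z_{i,b})\le\frac{\lambda^2}{2}\ell\,8^s$. There is an admissible $\Phi$ such that, for all $f,i,b$,
\[
W_{i,b}(f)\in Z_{i,b}\quad\Longrightarrow\quad(X-\alpha_{i,b})^s\text{ divides }\Phi_f(X).
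\]
\end{lemma}

\begin{proof}
The polynomials $\Phi$ that obey the degree bounds form an $\F_q$-space of dimension $\kappa\dim\cP$, which exceeds $\kappa h^s$ by \eqref{eq:dim}. For each pair $(i,b)$, expand
\[
\Phi=\sum_{u\ge0}(X-\alpha_{i,b})^u\,\Phi_{i,b,u}(Y),\qquad\Phi_{i,b,u}\in\cP.
\]
We require $\Phi_{i,b,u}\in\cI(Z_{i,b})$ for all $i$, $b$ and $u<s$. By \eqref{eq:B}, the number of homogeneous linear conditions is at most
\[
Bs^2\cdot\frac{\lambda^2}{2}\,\ell\,8^s\;\le\;\kappa\cdot2^{10}h^6\cdot s8^s\cdot h^{s/2}\;\le\;\kappa\,h^{7+2s/5+s/2}\;\le\;\kappa h^s.
\]
The second inequality uses $h\ge2^{10}$ and $s8^s\le16^s\le h^{2s/5}$. The third uses $s\ge70$. So a nonzero solution $\Phi$ exists.

Suppose that $z=W_{i,b}(f)$ lies in $Z_{i,b}$, and write $\alpha=\alpha_{i,b}$. The vector $(f(X),\dots,f(\gamma^{s-1}X))$ is congruent to $z$ modulo $X-\alpha$. For $u<s$, the polynomial $\Phi_{i,b,u}$ vanishes to order $s$ at $z$, so its value on this vector is divisible by $(X-\alpha)^s$. The terms with $u\ge s$ are divisible by $(X-\alpha)^s$ as well.
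\end{proof}

The second lemma is due to Guruswami and Rudra \cite{GR08}. We include the short proof.

\begin{lemma}\label{lem:roots}
If $\Phi$ is admissible, then fewer than $q^s$ polynomials $f$ of degree less than $\kappa$ satisfy $\Phi_f=0$.
\end{lemma}

\begin{proof}
Let $\theta$ be a root of $X^{q-1}-\gamma$ in the algebraic closure of $\F_q$. Then $\theta^{q^j}=\gamma^j\theta$ for all $j\ge0$. Hence $\theta$ has degree $q-1$ over $\F_q$, and $f(\gamma^j\theta)=f(\theta)^{q^j}$ for every $f\in\F_q[X]$.

Since $\kappa\le q-1$, the polynomial $\Phi(\theta,Y_1,\dots,Y_s)$ is nonzero, and $f\mapsto f(\theta)$ is injective on polynomials of degree less than $\kappa$. Since $hs\le hn<q$, the substitution $Y_j=V^{q^{j-1}}$ sends distinct monomials of $\Phi(\theta,Y)$ to distinct powers of $V$. Thus
\[
\Phi\bigl(\theta,V,V^q,\dots,V^{q^{s-1}}\bigr)
\]
is a nonzero polynomial in $V$ of degree at most $hs\,q^{s-1}<q^s$. If $\Phi_f=0$, then $f(\theta)$ is one of its roots.
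\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
We take the code of Definition~\ref{def:code}, with each symbol written as a string of bits.

\emph{Parameters.} A symbol has $M=2s\log r=(8t+16)s$ bits, so $8st\le M\le10st$. The block length $D=BN$ is a power of two. By \eqref{eq:N} and \eqref{eq:B},
\[
DM=2sB\cdot N\log r\le\lambda\kappa\cdot\frac{\lambda^2e}{2}\log r=\frac{\lambda^3}{2}\,\kappa\log q\le\lambda^3n=2^{6t+12}n.
\]
The map is $\F_2$-linear. By \eqref{eq:q} and Fact~\ref{fact:tower}, the inner code and the generator $\gamma$ can be found in time $\poly(n,2^t)$, and the encoding takes the same time.

\emph{List-recovery.} Let $T_{i,j}\subseteq\F_r^{2s}$, for $(i,j)\in[B]\times[N]$, be lists of size at most $\ell=2^{st/2}$. For $0\le b<s$, let $T_{i,j}^{\,b}\subseteq\F_r^s$ be the projection of $T_{i,j}$ to positions $b,\dots,b+s-1$. Let $Z_{i,b}$ be the set of candidates for the lists $T_{i,1}^{\,b},\dots,T_{i,N}^{\,b}$. By Theorem~\ref{thm:cost}, these sets satisfy the hypothesis of Lemma~\ref{lem:interp}. Let $\Phi$ be the resulting polynomial. It depends only on the lists.

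Suppose that $\Enc(f)_{i,j}\in T_{i,j}$ for at least $BN/h$ pairs $(i,j)$. Call a block $i$ \emph{good} if this happens for at least $N/(2h)$ indices $j$. The other blocks account for at most $BN/(2h)$ pairs, so at least $B/(2h)$ blocks are good. If $i$ is good, then $W_{i,b}(f)\in Z_{i,b}$ for every $0\le b<s$. Each good block therefore gives $s$ distinct roots of $\Phi_f$, each of multiplicity at least $s$. By \eqref{eq:B}, the total number of roots, with multiplicity, is at least
\[
\frac{B}{2h}\cdot s^2\;\ge\;2h\kappa s\;>\;(\kappa-1)(hs+1)\;\ge\;\deg\Phi_f.
\]
Hence $\Phi_f=0$. By Lemma~\ref{lem:roots} and \eqref{eq:q}, there are fewer than $q^s\le2^{s(\log n+15t)}$ such messages $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:code}]
Choose a constant $t\ge10$ with $2^{-t}\le1-\rho$. Given the input list size $\ell$, take $s=\max(70,\lceil\log\ell\rceil)$. Then $2^{st/2}\ge\ell$ and $s\le70\log\ell$. The condition $s(\log n+15t)\le n$ holds if $c$ is small enough in terms of $t$. Now apply Theorem~\ref{thm:code}.
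\end{proof}

\section{Linear-Degree Extractors for Low Min-Entropy}\label{sec:ext}

A symbol of our code has constant entropy rate, so we can finish with Zuckerman's extractor.

\begin{theorem}[Zuckerman \cite{Zuc07}]\label{thm:zuck}
For all constants $\alpha,\delta,\eps\in(0,1)$ and all sufficiently large $M$, there is an explicit strong $(\delta M,\eps)$-extractor for $M$-bit sources with output length at least $(1-\alpha)\delta M$ and degree $O(M)$.
\end{theorem}

The passage from list-recovery to min-entropy is standard \cite{TZ04,GUV09}. We spell it out in the proof.

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Put
\[
t=\max\bigl(\tau,\;10,\;\lceil\log(8/\eps)\rceil\bigr)\qquad\text{and}\qquad s=\Bigl\lfloor\frac{k-t}{\log n+15t}\Bigr\rfloor.
\]
Constants in this proof may depend on $\eps$. Since $\tau\le\log n$, we have $t=O(\log n)$. If $C$ is large enough, then $k\ge C\log n$ makes $s=\Omega(k/\log n)$ and makes $s$ larger than any prescribed constant. Also $s(\log n+15t)\le k\le n$.

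Let $\Enc\colon\bits^n\to(\bits^M)^D$ be given by Theorem~\ref{thm:code}. Let $\Ext_0$ be the strong $(M/25,\eps/2)$-extractor of Theorem~\ref{thm:zuck} with $\alpha=1/2$, and let $D_0=O(M)$ be its degree. For a seed $(y,y_0)\in[D]\times[D_0]$, define
\[
\Ext\bigl(x,(y,y_0)\bigr)=\Ext_0\bigl(\Enc(x)_y,\;y_0\bigr).
\]
The degree is $DD_0=O(DM)=O(2^{6t}n)$, so $d\le\log n+6\tau+O(1)$. The output length is at least $M/50=\Omega(st)=\Omega(\tau k/\log n)$. The running time is $\poly(n,2^t)=\poly(n)$.

It remains to bound the error. Let $X$ be a $k$-source. For $y\in[D]$, put
\[
T_y=\bigl\{w\in\bits^M:\Pr[\Enc(X)_y=w]>2^{-st/2}\bigr\}\qquad\text{and}\qquad p_y=\Pr[\Enc(X)_y\in T_y].
\]
Then $|T_y|\le2^{st/2}$. By Theorem~\ref{thm:code}, at most $2^{s(\log n+15t)}\le2^{k-t}$ strings $x$ satisfy $\Enc(x)_y\in T_y$ for at least a $2^{-t}$ fraction of the indices $y$. The source $X$ equals one of these strings with probability at most $2^{-t}$. Therefore
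\begin{equation}\label{eq:avg}
\frac1D\sum_{y\in[D]}p_y\le2\cdot2^{-t}\le\frac\eps4.
\end{equation}

Fix $y$, and let $\eta_y$ be the distance of $\bigl(y_0,\Ext_0(\Enc(X)_y,y_0)\bigr)$ from uniform, where $y_0$ is uniform. Suppose first that $p_y\le1/2$. Conditioning $\Enc(X)_y$ on lying outside $T_y$ changes its distribution by $p_y$ in statistical distance. The conditioned variable has min-entropy at least
\[
\frac{st}{2}-1\;\ge\;\frac{2st}{5}\;\ge\;\frac{M}{25}.
\]
Hence $\eta_y\le p_y+\eps/2$. If instead $p_y>1/2$, then $\eta_y\le1\le2p_y$. In both cases $\eta_y\le2p_y+\eps/2$. The distance of the seed and output of $\Ext$ from uniform is the average of the $\eta_y$. By \eqref{eq:avg}, this is at most $\eps$.
\end{proof}

Theorem~\ref{thm:main} is the case $\tau=1$.

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Let $C$ be as in Theorem~\ref{thm:main}, and assume $n\ge2$. If $k<C\log n$, output a seed of length $\lceil\log n\rceil$, which is $\Omega(k)$. Otherwise take the strong extractor of Theorem~\ref{thm:main}, pad its seed to length at least $\log n$ if necessary, and append the seed to the output. The output length is then at least
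\[
\log n+\frac{k}{C\log n}\ge2\sqrt{k/C}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sampler}]
We use the correspondence between extractors and samplers from \cite{Zuc97}. Put $k=\lceil C'm\log(u+m)\rceil$ and $n=u+k+1$. If the constant $C'$ is large enough, then $k\ge Cm\log n$. Theorem~\ref{thm:main} then gives a $(k,\eps)$-extractor of degree $O(n)$, whose output we truncate to $m$ bits. The sampler picks a uniform $x\in\bits^n$ and outputs $\Ext(x,y)$ for all seeds $y$.

Fix $F\colon\bits^m\to[0,1]$. Fewer than $2^k$ strings $x$ overestimate the mean of $F$ by more than $\eps$, since otherwise the uniform distribution on these strings would be a $k$-source that violates the extractor property. The same holds for underestimates. The failure probability is thus at most $2^{k+1-n}=2^{-u}$.
\end{proof}

\section{Future Directions}\label{sec:future}

\begin{enumerate}
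\item \emph{Linear output length.} The first version of Open Problem~\ref{open} remains open. Our factor $\log n$ is lost in a single place, the bound $q^s$ of Lemma~\ref{lem:roots}. If the code of Definition~\ref{def:code}, or a subcode of constant rate, had output list size $\ell^{O(1)}$ for constant $t$, then the proof in Section~\ref{sec:ext} would give $m=\Omega(k)$.

\item \emph{List-recovery at capacity.} Our rate is a small constant. Can one approach the radius $1-R$ at every rate $R$, with alphabet size $\ell^{O(1)}$, for $\ell$ growing as fast as in Corollary~\ref{cor:code}?

\item \emph{Dependence on the error.} The optimal degree is $\Theta(n/\eps^2)$ for $k\le n/2$ \cite{RT00}. Our extractors are stated for constant $\eps$, and we have not tried to optimize the dependence on it.
\end{enumerate}

\end{document}
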